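\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathbf{X}}
\renewcommand{\a}{\mathfrak a}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}

\title{Rigidity of Anosov actions up to measurable time change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a measurable form of the Katok--Spatzier rigidity conjecture for all positively transitive Anosov actions of $\R^\kappa$. Either a finite cover of the action is smoothly conjugate to a homogeneous action, or, with respect to the SRB measure, a measurable time change of a finite extension factors onto a flow of positive entropy. One Anosov element suffices, and nothing is assumed about the manifold, the Lyapunov spectrum or the existence of an invariant volume. As a consequence, such an action of rank $\kappa\geq 2$ is homogeneous up to a finite cover as soon as it is exponentially mixing. The proof combines normal forms on stable leaves, entropy theory and the spectral theory of the leading Ruelle--Taylor resonance.
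\end{abstract}

\maketitle

\section{Introduction}

An Anosov flow can be perturbed in infinitely many independent ways, and most of its invariant structures are only H\"older continuous. For Anosov actions of $\R^\kappa$ with $\kappa\geq 2$ the picture is expected to be very different. The classical examples are of three kinds:
\begin{itemize}
\item Weyl chamber flows on compact locally symmetric spaces, and their twisted versions;
\item suspensions of $\Z^\kappa$-actions by automorphisms of tori and nilmanifolds;
\item actions built over an Anosov flow, such as products and skew products.
\end{itemize}
The first two kinds are homogeneous. Katok and Spatzier conjectured that a transitive Anosov action is homogeneous, up to a finite cover, unless it factors onto a flow. Vinhage \cite{Vin} disproved this statement by reparametrizing the orbits of a product, which destroys the factors. He then asked whether an action is homogeneous when \emph{none of its time changes} factors onto a flow, time changes and factors being smooth.

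Few tools apply to a general Anosov action, since only one cone of elements is known to be hyperbolic. One of them is the theory of Ruelle--Taylor resonances of Guedes Bonthonneau, Guillarmou, Hilgert and Weich \cite{BGHW}, which provides a canonical SRB measure. These authors proposed to approach the regularity of this measure, and the rigidity conjecture, through exponential mixing.

In this article we answer Vinhage's question affirmatively when time changes and factors are taken in the measurable category, and we deduce rigidity from exponential mixing. The main features of the result are the following.
\begin{enumerate}
\item The action need not be totally Anosov, Cartan or conformal. Resonances between Lyapunov exponents and Jordan blocks are allowed.
\item No invariant volume is assumed. The smoothness of the SRB measure is part of the conclusion.
\item The obstruction depends only on the measure theoretic isomorphism class of the action, whereas the conjugacy we obtain is $C^\infty$.
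\end{enumerate}

\subsection{Statement of the main results}
Let $\tau$ be a smooth locally free action of $\a=\R^\kappa$ on a closed connected manifold $\M$. We write $ax$ for $\tau(a)x$, and $X_a$ for the vector field generating $t\mapsto\tau(ta)$. The action is \emph{Anosov} if there is a continuous invariant splitting
\[
T\M=E_0\oplus E_s\oplus E_u,
\]
with $E_0$ tangent to the orbits, such that some element uniformly contracts $E_s$ and uniformly expands $E_u$. These elements form an open convex cone $\W$, the \emph{Weyl chamber}. The action is \emph{positively transitive} (or \emph{cone transitive}) if some point has a dense orbit under a closed subcone of $\W\cup\{0\}$. This holds for every volume preserving Anosov action, and for the suspension of every $\Z^\kappa$-action with a transitive Anosov element. Such an action has a unique invariant probability measure $\mu$ with absolutely continuous conditional measures on the stable leaves, the \emph{SRB measure} \cite[Theorem 1]{BGW}.

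An action is \emph{homogeneous} if it has the form $\Gamma gK\mapsto \Gamma g\iota(a)K$ on $\Gamma\backslash G/K$. Here $G$ is a Lie group, $\Gamma$ a cocompact lattice, $K$ a compact subgroup and $\iota$ a homomorphism from $\a$ to the centralizer of $K$.

We now describe the obstruction. A \emph{finite extension} is an ergodic action of $\a$ on a standard probability space $X$ with a finite-to-one factor map onto $(\M,\mu)$. Its measure is again denoted by $\mu$. A \emph{time change} of $X$ is given by a measurable cocycle $\mathbf c:\a\times X\to\a$ with $|\mathbf c(a,x)-a|\leq |a|/2$. Each $\mathbf c(\cdot,x)$ is then a bi-Lipschitz homeomorphism, and $\tilde\tau(\mathbf c(a,x))x=ax$ defines an action $\tilde\tau$. It preserves the probability measure $\tilde\mu$ proportional to $\det(\partial_a\mathbf c(0,x))\,\mu$. A \emph{rank one factor} of $\tilde\tau$ is a measure preserving flow $(Y,\nu,g_t)$ with a map $\pi:(X,\tilde\mu)\to(Y,\nu)$ such that $\pi\circ\tilde\tau(a)=g_{\chi(a)}\circ\pi$ for some $\chi\in\a^*\setminus\{0\}$. In terms of the original action,
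\begin{equation}\label{eq:factor}
\pi(ax)=g_{\chi(\mathbf c(a,x))}\,\pi(x).
\end{equation}
We call $\tau$ \emph{irreducible} if no time change of a finite extension has a rank one factor of positive entropy. Factors of zero entropy have to be tolerated, because every suspension factors onto a circle.

\begin{theorem}\label{thm:main}
Let $\tau$ be a smooth positively transitive Anosov action of $\R^\kappa$. If $\tau$ is irreducible, then $\mu$ is a smooth volume and the lift of $\tau$ to a finite cover of $\M$ is $C^\infty$ conjugate to a homogeneous action.
\end{theorem}

Irreducibility can be read off from the decay of correlations. We say that $a\in\a\setminus\{0\}$ is \emph{exponentially mixing} if there are $C,\gamma,p>0$ and a compactly supported probability measure $\rho$ on $\a$ such that, for all $u,v\in C^\infty(\M)$ and $t\geq0$,
\begin{equation}\label{eq:mixing}
\Big|\iint u((ta+a')x)\,v(x)\,d\mu(x)\,d\rho(a')-\int u\,d\mu\int v\,d\mu\Big|\leq Ce^{-\gamma t}\|u\|_{C^p}\|v\|_{C^p}.
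\end{equation}
For $\rho=\delta_0$ this is the usual notion. The average over $\rho$ serves to include suspensions.

\begin{theorem}\label{thm:mixing}
Let $\tau$ be a smooth positively transitive Anosov action of $\R^\kappa$. Assume that every hyperplane of $\a$ contains an exponentially mixing element, which is the case if all nonzero elements of one $2$-plane are exponentially mixing. Then $\tau$ is irreducible. Hence $\mu$ is smooth and $\tau$ is homogeneous up to a finite cover.
\end{theorem}

The hypothesis holds for Weyl chamber flows of irreducible higher rank lattices \cite{KaSp94}, and for suspensions of higher rank actions by ergodic nilmanifold automorphisms \cite{GoSp15}. So these standard models are irreducible in our sense.

Time changes are not needed when the derivative is measurably conformal.

\begin{theorem}\label{thm:conformal}
Let $\tau$ be a smooth positively transitive Anosov action. Assume that for each nonzero Lyapunov functional $\chi$ of $\mu$, the hyperplane $\ker\chi$ acts ergodically and the Oseledets bundle $E^\chi$ has a measurable Euclidean norm with $\|d\tau(a)v\|=e^{\chi(a)}\|v\|$. Then the conclusion of Theorem~\ref{thm:main} holds.
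\end{theorem}

For a non-homogeneous action, the time change and the factor that we construct are only measurable transversally to the orbits. We do not prove that they can be chosen smooth, nor that the time change can be avoided for totally Anosov actions.

\subsection{Relation to previous results}
For $\Z^\kappa$-actions on infranilmanifolds, the conjecture was proved by Fisher, Kalinin and Spatzier \cite{FKS13} for totally Anosov actions (those with a dense set of Anosov elements), and by Rodriguez Hertz and Wang \cite{RHW14} with one Anosov element. There a topological model is available from the start. On arbitrary manifolds, the closest results concern totally Anosov actions. Spatzier and Vinhage \cite{SV}, following \cite{KSp07}, settled the case of one-dimensional coarse Lyapunov foliations, with smooth factors. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} treated volume preserving actions with transitive Lyapunov hyperplanes and measurably conformal Oseledets spaces; this should be compared with Theorem~\ref{thm:conformal}. See also \cite{KS06,DX20} for totally nonsymplectic actions and \cite{MS26} for time changes of products.

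Several of the ideas we use come from earlier work. The use of Lyapunov hyperplanes to spread leafwise structures goes back to Katok and Spatzier \cite{KaSp96}. Measurable time changes which synchronize a Lyapunov cocycle were introduced by Kalinin, Katok and Rodriguez Hertz \cite{KKRH11}; for the related notion of Kakutani equivalence see \cite{KKVW}. Our factors are variants of the scenery flows of fractal geometry \cite{Hoc12}. We pass from measurable to continuous flags by the invariance principle, as in \cite{KS13}, and the last step of the proof is in the spirit of \cite{GoSp99,KSp07}.

\subsection{Outline of the article}
Section~\ref{sec:prelim} contains the facts on linear extensions and on the leading resonance that we need. In Section~\ref{sec:leaves} we write each stable leaf as a tower of Euclidean spaces on which the action is conformal. Zooming along one floor of this tower is a rank one factor of a time change, and its entropy can vanish only if the object under observation is translation invariant. This gives the leafwise smoothness of invariant sections. In Section~\ref{sec:cocycles} the same principle is applied to distributions and gives cocycle rigidity. Theorems~\ref{thm:main} and~\ref{thm:conformal} are proved in Section~\ref{sec:homogeneous}, and Theorem~\ref{thm:mixing} in Section~\ref{sec:mixing}. Appendix~\ref{app} states the results we quote from smooth ergodic theory.

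\section{Geometric preliminaries}\label{sec:prelim}

\subsection{The SRB measure}
We assume that $E_s$ and $E_u$ are nonzero, since otherwise $\M$ is a single orbit. The measure $\mu$ is ergodic and has full support \cite[Theorem 1]{BGW}. Its conditional densities on stable plaques are given by the usual infinite product of Jacobians \cite[\S6.1]{LY85}, so they are positive and uniformly smooth. Sections~\ref{sec:prelim} to~\ref{sec:cocycles} use no other property of $\mu$, apart from irreducibility.

We fix a Riemannian metric and denote by $B_\varrho(x)$ the ball of radius $\varrho$ in the stable leaf $W^s(x)$. We put $B(x)=B_1(x)$, and scale the metric so that the $B_2(x)$ are uniform coordinate balls. Let $E_s\oplus E_u=\bigoplus E^\chi$, with $\chi\in\a^*$, be the Oseledets splitting. By \cite{PS71} we can fix $b\in\W$ such that $f:=\tau(b)$ is ergodic and the numbers $\chi(b)$ are distinct.

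An identity between measurable objects is meant to hold for each $a$ and almost every $x$. It can then be made to hold for all $a$ on an invariant conull set \cite[Appendix B]{Zim84}. If $c:\a\times X\to\R$ is a cocycle over an ergodic action and $|c(a,x)|\leq C|a|$, then
\begin{equation}\label{eq:mean}
c(a,x)=\int c(a,\cdot)\,d\mu+o(|a|)\quad\text{for almost every }x.
\end{equation}
This follows from Birkhoff's theorem in a dense set of directions. The integral is linear in $a$, and we call it the \emph{mean} of $c$.

\subsection{Linear extensions}
A \emph{linear extension} is a smooth real vector bundle $F\to\M$ with a smooth fiberwise linear lift of $\tau$. Sections are pulled back by $(a^*v)(x)=a^{-1}v(ax)$, and the generators $\X_a=\partial_t|_{t=0}(ta)^*$ form an admissible lift in the sense of \cite{BGHW}.

\begin{lemma}\label{lem:uniform}
Let $v$ be a continuous invariant section of a linear extension. If $v$ is smooth along almost every stable leaf, then it is uniformly smooth along all stable leaves.
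\end{lemma}
\begin{proof}
Let $\|v\|_{p,x}$ be the $C^p$ norm of $v$ on $B(x)$. Differentiating $v=(nb)^*v$ gives, for large $n$,
\[
\|v\|_{p,x}\leq C_pe^{(C-\gamma p)n}\|v\|_{p,f^nx}+C_{p,n}\|v\|_{p-1,f^nx},
\]
where $\gamma>0$ is a contraction rate of $f$ on $E_s$. Take $p>C/\gamma$, fix $n$ large, and interpolate the last term between $C^0$ and $C^p$. We get $\|v\|_{p,x}\leq\frac12\|v\|_{p,f^nx}+C'$. Iteration and Poincar\'e recurrence yield $\|v\|_{p,x}\leq 2C'$ for almost every $x$. Such points are dense, and the Arzel\`a--Ascoli theorem concludes the proof.
\end{proof}

An extension is \emph{isometric} if it preserves a smooth Euclidean metric. Let $I_{x,y}:F_x\to F_y$ be smooth isometric identifications of nearby fibers, with $I_{x,x}=\mathrm{Id}$. For $y\in W^s(x)$ the \emph{stable holonomy} is
\[
\mathrm{Hol}_{x,y}=\lim_{n\to\infty}f^{-n}\circ I_{f^nx,f^ny}\circ f^n.
\]
All derivatives of $f^n|_{B(x)}$ are exponentially small, so the limit converges uniformly with all its derivatives along the leaves. The holonomies are isometries, satisfy $\mathrm{Hol}_{y,z}\mathrm{Hol}_{x,y}=\mathrm{Hol}_{x,z}$, and commute with the action. The same construction applies to unstable leaves, and to extensions by affine isometries. A section over a leaf is \emph{parallel} if it is invariant under holonomy.

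If $v$ is an invariant section, then $|v(y)-\mathrm{Hol}_{x,y}v(x)|$ does not change when $f$ is applied to $x$ and $y$. Therefore continuous invariant sections are parallel along all stable and unstable leaves. By the theorems of Lusin and Birkhoff, measurable invariant sections are parallel along almost every stable leaf.

\subsection{The leading resonance}
Let $F$ be an isometric extension. By \cite[Lemma 4.14]{BGHW} and its proof, applied at $\lambda=0$, there is a probability density $\psi\in C_c^\infty(\W)$ such that
\[
R:=\int\psi(a)\,(-a)^*\,da
\]
is the sum of a compact operator and an operator of norm at most $1/2$ on an anisotropic Sobolev space $\mc H$. This is a space of distributions which contains $C^\infty(\M;F)$. Its Sobolev order can be taken as large as we like in a conic neighborhood of $E_s^*$, the annihilator of $E_0\oplus E_s$.

\begin{lemma}\label{lem:resonance}
There are $\theta<1$ and $p$ with the following properties. For each $v\in C^\infty(\M;F)$ there is a continuous invariant section $\Pi v$ such that, for all $x$ and $\zeta\in C_c^\infty(B(x);F)$,
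\begin{equation}\label{eq:leafmixing}
\Big|\int_{B(x)}\cjg R^nv-\Pi v,\zeta\cjd\Big|\leq C_v\theta^n\|\zeta\|_{C^p}.
\end{equation}
Moreover $\Pi a^*=\Pi$, $\|\Pi v\|_\infty\leq\|v\|_\infty$, and
\begin{equation}\label{eq:variance}
\Big\|\sum_{i<n}R^i(v-\Pi v)\Big\|_{L^2(\mu)}^2\leq C_vn.
\end{equation}
\end{lemma}
\begin{proof}
By the local limit theorem, $\|\psi^{*n}(\cdot+a)-\psi^{*n}\|_{L^1}\to0$ locally uniformly in $a$. Hence $R^n(a^*v-v)$ and $R^n(Rv-v)$ tend to $0$ uniformly. Write $v=v_1+v_2$ according to the spectral subspaces of $R$ on $\mc H$ for $\{|z|\geq1\}$ and $\{|z|<1\}$. The first subspace is finite dimensional, and $\|R^nv_2\|_{\mc H}=O(\theta^n)$. Thus $R^n(R-1)v_1\to0$, which forces $Rv_1=v_1$. So $R^nv$ converges exponentially fast in $\mc H$.

The functional $w\mapsto\int_{B(x)}\cjg Rw,\zeta\cjd$ pairs $w$ with a smooth density on a piece of weak stable leaf, whose conormal bundle is $E_s^*$. It is therefore bounded on $\mc H$, with norm at most $C\|\zeta\|_{C^p}$ uniformly in $x$. This gives \eqref{eq:leafmixing}, with a limit $\Pi v$ which is bounded by $\|v\|_\infty$ on each leaf and depends weakly continuously on the leaf. On almost every leaf it agrees with the weak limit of $R^nv$ in $L^2(\mu)$, which is an invariant section. So $\Pi v$ is parallel on almost every stable leaf, and then on every stable leaf because $\mu$ has full support. Weak continuity now implies that $\Pi v$ is continuous.

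The section $\phi=v-\Pi v$ is uniformly smooth along stable leaves. Disintegrating $\mu$ in \eqref{eq:leafmixing} gives $\cjg R^i\phi,\phi\cjd_{L^2(\mu)}=O(\theta^i)$. For $|z|\leq1$ and $s=1-1/n$ we have
\[
\Big|\sum_{i<n}z^i\Big|^2\leq\frac{9}{|1-sz|^2}\leq 9n\operatorname{Re}\frac1{1-sz}.
\]
Since $R$ is a normal contraction of $L^2(\mu)$, the spectral theorem bounds the left side of \eqref{eq:variance} by $9n\sum_i|\cjg R^i\phi,\phi\cjd|$.
\end{proof}

\section{Normal forms and rank one factors}\label{sec:leaves}

\subsection{Triangular charts}
Given a decomposition $\R^d=\R^{d_1}\times\dots\times\R^{d_m}$ and weights $w_1,\dots,w_m>0$, we call a map $z\mapsto z'$ of $\R^d$ \emph{triangular} if
\begin{equation}\label{eq:triangular}
z_j'=e^{c_j}O_jz_j+P_j(z_{j+1},\dots,z_m),\qquad j=1,\dots,m.
\end{equation}
Here $c_j\in\R$ and $O_j\in O(d_j)$ are constant, and $P_j$ is a polynomial of weighted degree at most $w_j$, the variable $z_i$ having weight $w_i$. Triangular maps form a group. They have constant Jacobian and preserve the space of polynomials of weighted degree at most $w$, for each $w$.

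We fix an increasing partition $\xi$ subordinate to the stable foliation, as in Appendix~\ref{app:partition}.

\begin{prop}\label{prop:charts}
There are a finite extension $X$, to which the stable leaves and $\xi$ lift, and a measurable family of smooth diffeomorphisms $h_x:W^s(x)\to\R^d$, $x\in X$, with the following properties.
\begin{enumerate}[(i)]
\item The maps $h_{ax}\circ a\circ h_x^{-1}$, and the maps $h_y\circ h_x^{-1}$ for almost every $y\in W^s(x)$, are triangular. We write $c_j(a,x)$ for the constants $c_j$ of the first map.
\item The chart $h_x$ depends only on the atom $\xi(x)$. The function $r_j:=-c_j(b,\cdot)$ is nonnegative and constant on atoms.
\item The cocycle $c_j$ is measurably cohomologous to a cocycle $\bar c_j$ with $|\bar c_j(a,x)|\leq C|a|$ and $\bar c_j(nb,x)\leq C-\gamma n$ for $n\geq0$, where $\gamma>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\chi_1(b)<\dots<\chi_l(b)<0$ be the stable exponents. The normal forms of Appendix~\ref{app:normal} give almost every leaf $W$ an atlas. In the $i$-th block of coordinates, its transition maps are the sum of a constant linear map and a polynomial in the later blocks. These linear maps define a vector space $E_i(W)$ attached to the leaf, which is identified with $E^{\chi_i}(x)$ for almost every $x\in W$. The action maps $E_i(W)$ linearly onto $E_i(aW)$.

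Consider the measurable families $x\mapsto\sigma(x)$ of probability measures on the manifold of full flags of $E_i(W^s(x))$. They form a weak-$*$ compact convex set. Those which are constant on the atoms of $f^{-n}\xi$ form a nonempty closed convex subset, which decreases with $n$. The intersection of these subsets consists of the families that depend only on the leaf, and $\a$ acts on it by commuting continuous affine maps. The Markov--Kakutani theorem gives an invariant family $\sigma_i$ depending only on the leaf.

By ergodicity and Appendix~\ref{app:flags}, almost all $\sigma_i(x)$ lie in one orbit $\mathrm{GL}/L_i$. A finite index subgroup of $L_i$ preserves a flag together with a conformal structure on each successive quotient. We thus get on each $E_i(W)$ a finite set of such conformal flags, equivariantly in $W$. Let $X$ be an ergodic component of the space of points $x$ marked with one element of each of these finite sets. It is a union of lifted leaves, as is every invariant set up to a null set. Normal form charts adapted to the marked flags satisfy (i), with $w_j=-\chi_i(b)$ when the $j$-th block is part of $E_i$.

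Choose measurably one such chart for each atom of $\xi$. Rescale its $j$-th block so that
\[
\sup\big\{|z_j-z_j'|\ :\ z,z'\in h_x(\operatorname{int}\xi(x)),\ z_{>j}=z'_{>j}\big\}=1 .
\]
Then $f\xi(x)\subset\xi(fx)$ gives (ii). The spaces $V_j=\operatorname{span}(\partial_{z_1},\dots,\partial_{z_j})$ form an invariant flag in $E_s$. Let $d_j\bar c_j(a,x)$ be the logarithm of the Jacobian of $d\tau(a)$ on $V_j/V_{j-1}$, computed with the Riemannian metric. Computed in the charts, the same quantity is $d_jc_j(a,x)$. This proves (iii).
\end{proof}

Since $r_j$ is nonnegative and cohomologous to a bounded function, it is integrable. By (iii) its Birkhoff sums tend to $+\infty$. Poincar\'e recurrence then shows that for a finite measurable function $\lambda$ on $X$,
\begin{equation}\label{eq:noscale}
\lambda\circ f=e^{r_j}\lambda\quad\Longrightarrow\quad\lambda=0\ \text{ almost everywhere}.
\end{equation}

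\subsection{Scenery factors}
Until the end of the proof of Theorem~\ref{thm:main} we assume that $\tau$ is irreducible. This assumption enters only through the next proposition. One should think of $\Theta(x,t)$ as what is seen from $x$, in the direction $z_j$, at scale $e^t$.

\begin{prop}\label{prop:key}
Fix $j$, and let a compact metrizable group $K$ act on a standard Borel space $Z$. Let $\Theta:X\times\R\to Z$ be measurable and satisfy
\[
\Theta(ax,t+c_j(a,x))=k(a,x)\,\Theta(x,t),
\]
where $k$ is a $K$-valued cocycle such that $k(b,\cdot)$ is constant on the atoms of $\xi$. Then, for almost every $t$, the map $\Theta(\cdot,t)$ is essentially constant on almost every atom.
\end{prop}
\begin{proof}
We drop the index $j$. Let $Y=L^0(\R;Z)$ be the space of measurable maps modulo null sets, with the flow $g_sy=y(\cdot-s)$, and put $\pi(x)=\Theta(x,\cdot)$. Then $\pi(ax)=k(a,x)g_{c(a,x)}\pi(x)$. Let $\Sigma$ be the special flow with roof $r$ over the map $(x,k)\mapsto(fx,k(b,x)k)$ of $X\times K$. The formula
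\[
\hat\pi(x,k,s)=k^{-1}g_{-s}\pi(x),\qquad 0\leq s<r(x),
\]
defines a factor map from $\Sigma$ to the flow $g_{-s}$. Let $\hat\nu$ be the image of the invariant probability measure of $\Sigma$, and let $\nu$ be its projection to $Y/K$.

We claim that $(Y/K,\nu)$ is a rank one factor of a time change of $X$. Let $\chi$ be the mean of $\bar c$, so that $\chi(b)<0$. For $\eps>0$ the function
\[
\ell(x)=\log\int_\a e^{\bar c(a,x)-\chi(a)-\eps|a|}\,da
\]
is finite by \eqref{eq:mean}. A translation of the variable of integration shows that $c'(a,x):=\bar c(a,x)+\ell(ax)-\ell(x)$ satisfies $|c'(a,x)-\chi(a)|\leq\eps|a|$. For small $\eps$,
\[
\mathbf c(a,x):=a+\frac{c'(a,x)-\chi(a)}{\chi(b)}\,b
\]
is therefore a time change with $\chi\circ\mathbf c=c'$. Write $c'=c+\ell'\circ a-\ell'$. Then $\pi'(x):=g_{\ell'(x)}\pi(x)$, taken modulo $K$, satisfies \eqref{eq:factor}. A flow invariant subset of $Y/K$ has the same preimage under $\pi$ and $\pi'$, and this preimage is null or conull. So the invariant measures $\nu$ and $\pi'_*\tilde\mu$ agree on invariant sets, and hence are equal. This proves the claim.

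By irreducibility $\nu$ has zero entropy. So does its isometric extension $\hat\nu$. Now consider the partition of $\Sigma$ into the sets $\xi(x)\times\{k\}\times\{s\}$. The functions $r$ and $k(b,\cdot)$ are constant on atoms of $\xi$, so the forward flow maps each of these sets into another one. The forward images of the partition separate points. By Rokhlin's theorem (Appendix~\ref{app:partition}), the zero entropy factor $\hat\pi$ is measurable with respect to this partition. Thus $\pi$ is essentially constant on almost every atom on which $r>0$. Finally, if $\pi$ is essentially constant on $\xi(fx)$ then it is so on $\xi(x)$, and almost every forward orbit meets $\{r>0\}$.
\end{proof}

\subsection{Leafwise regularity of invariant sections}

\begin{prop}\label{prop:polynomial}
Let $\mc F_x\subset L^0(W^s(x))$, $x\in X$, be a measurable family of finite dimensional spaces of functions. Assume that it depends only on the leaf and is equivariant under the action. Then, for almost every $x$, the elements of $\mc F_x$ are polynomials in the chart $h_x$.
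\end{prop}
\begin{proof}
We prove by descending induction on $j$ that the statement holds for all families whose functions depend only on $z_j,\dots,z_m$. For $j=m+1$ there is nothing to prove.

Let $\mc F$ be such a family. For $z=h_x(x)$ set
\[
S_x=\{w\mapsto\phi(z_j+w,z_{>j})\ :\ \phi\in\mc F_x\},\qquad \Theta(x,t)=\{\varphi(e^t\,\cdot)\ :\ \varphi\in S_x\}.
\]
By Fubini's theorem these are well defined finite dimensional subspaces of $L^0(\R^{d_j})$ for almost every $x$. By \eqref{eq:triangular}, Proposition~\ref{prop:key} applies with $K=O(d_j)$. Hence $S_x$ is essentially constant on atoms. It is then invariant under almost every small translation, and so under all translations.

A translation invariant finite dimensional space of measurable functions consists of matrix coefficients of a representation of $\R^{d_j}$. These are sums $\sum q_i(w)e^{\lambda_i(w)}$, where the $\lambda_i$ are complex linear forms and the $q_i$ are polynomials of degree less than $\dim\mc F_x$. Let $\lambda(x)$ be the largest norm of a form occurring in $S_x$. Then $\lambda\circ f=e^{r_j}\lambda$, so $\lambda=0$ by \eqref{eq:noscale}. Therefore each $\phi\in\mc F_x$ can be written as
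\[
\phi=\sum_{|\alpha|<\dim\mc F_x}z_j^\alpha\,\phi_\alpha(z_{>j}),\qquad\text{with}\quad \phi_\alpha=\sum_\beta\frac{(-z_j)^\beta}{\alpha!\,\beta!}\,\partial_{z_j}^{\alpha+\beta}\phi .
\]
Consider the span of the products $q\,\partial_{z_j}^\alpha\phi$, where $\phi\in\mc F_x$ and $q$ is a polynomial of weighted degree at most $w_j\dim\mc F_x$. It is finite dimensional. It does not depend on the chart, because on functions of $z_{\geq j}$ a triangular map changes $\partial_{z_j}$ by a constant matrix. Its elements which depend only on $z_{>j}$ form an equivariant family that contains all the $\phi_\alpha$. By induction the $\phi_\alpha$ are polynomials.
\end{proof}

\begin{cor}\label{cor:sections}
A measurable invariant section $v$ of a linear extension $F$ agrees almost everywhere with a smooth section on almost every stable leaf.
\end{cor}
\begin{proof}
Multiply the lift by a character of $\a$ so that $f$ strongly contracts the fibers. View $F$ as an open subset of the closed manifold $\mathbb P(F\oplus\R)$, and $\mu$ as a measure on the zero section. The stable manifold of $0_x$ is then $F|_{W^s(x)}$. In its normal form coordinates, consider the polynomials whose weighted degree is at most the largest weight. They form a finite dimensional space which contains the coordinates, depends only on the leaf and is equivariant. Their fiber derivatives along the zero section form a finite dimensional space $\mc P_x$ of smooth sections of $F^*$ over $W^s(x)$, which spans every fiber. The family $\mc P_x$ is also equivariant for the original lift. By Proposition~\ref{prop:polynomial}, the functions $\cjg q,v\cjd$ with $q\in\mc P_x$ are smooth.
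\end{proof}

\section{Cocycle rigidity via the leading resonance}\label{sec:cocycles}

Let $F$ be an isometric extension. A \emph{smooth cocycle} is a smooth family of sections $\beta(a)$ with $\beta(a+a')=\beta(a)+a^*\beta(a')$. Lemma~\ref{lem:resonance} solves the cohomological equation in leafwise distributions. We shall show that a wavelet transform of the solution is a function, to which Proposition~\ref{prop:key} applies.

\begin{prop}\label{prop:cocycle}
For every smooth cocycle $\beta$ there are a continuous section $u$ and a linear map $\beta_0$ from $\a$ to the continuous invariant sections such that
\[
\beta(a)=\beta_0(a)+u-a^*u .
\]
\end{prop}
\begin{proof}
\emph{Step 1: a distributional solution.} The map $\beta_0(a)=\Pi\beta(a)$ is additive and continuous, hence linear. Put
\[
\beta_1=\beta-\beta_0,\qquad \phi=\int\beta_1(-a)\psi(a)\,da,\qquad u_n=\sum_{i<n}R^i\phi .
\]
The cocycle identity gives $a^*\phi-\phi=(R-1)\beta_1(a)$, and so $a^*u_n-u_n=(R^n-1)\beta_1(a)$. By \eqref{eq:leafmixing}, on every stable leaf $u_n$ converges to a distribution $u$. This distribution depends weakly continuously on the leaf and satisfies $u-a^*u=\beta_1(a)$.

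The operators $v\mapsto a^*v+\beta(a)$ come from an extension by affine isometries. On each stable leaf, subtract from $u$ a parallel section of this affine extension. Express the difference in the chart $h_x$ and in a parallel orthonormal frame of $F$ that depends only on $\xi(x)$. We obtain a vector valued distribution $D_x$ on $\R^d$, defined modulo constants. Up to orthogonal changes of frame, it is equivariant under the action and under changes of chart.

It suffices to show that $D_x$ is constant for almost every $x$. Indeed, $u$ is then parallel for the affine extension on almost every leaf. By weak continuity and full support it is so on every leaf, and it is a continuous section.

The conditional densities of $\mu$ have bounded distortion. So \eqref{eq:variance} and Fatou's lemma give $\liminf_n n^{-1}\|u_n\|^2_{L^2(B_\varrho(x))}<\infty$ for all $\varrho$ and almost every $x$. Combining this with \eqref{eq:leafmixing}, we find for almost every $x$ and every bounded set of $\R^d$ a constant $C$ and infinitely many $n$ such that
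\begin{equation}\label{eq:logbound}
|\cjg D_x,\zeta\cjd|\leq C\sqrt n\,\|\zeta\|_{L^2}+C\theta^n\|\zeta\|_{C^p}
\end{equation}
for all test functions $\zeta$ supported in that set.

We now assume that $D_x$ is independent of $z_1,\dots,z_{j-1}$ and prove that it is independent of $z_j$. Let $q\in C_c^\infty(\R^{d_j})$ be radial with integral $1$. Define a distribution on $\R^d\times\R$ by
\[
\Phi_x(z,t)=\int e^t\,(\nabla_{z_j}D_x)(z_j+e^tw,z_{>j})\,q(w)\,dw .
\]
If $T$ is one of the triangular maps of Proposition~\ref{prop:charts}(i), going from the chart at $y$ to the chart at $x$ and with constant $c_j$, then
\begin{equation}\label{eq:wavelet}
\Phi_x(Tz,t+c_j)=k\,\Phi_y(z,t)
\end{equation}
for a constant orthogonal matrix $k$.

\smallskip
\emph{Step 2: $\Phi_x$ is locally square integrable.} Suppose not. Then there are a bounded open interval $I$ and a set $\Omega_0\subset X$ of positive measure such that $\Phi_y\notin L^2(h_yB(y)\times I)$ for $y\in\Omega_0$. After shrinking $\Omega_0$, the charts $h_y$ are uniformly bi-Lipschitz on $B_2(y)$.

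Let $\Lambda$ be a positive integer. For each $y\in\Omega_0$ there is a test function $\eta_y$ on $h_yB(y)\times I$ with
\[
\|\eta_y\|_{L^2}=1,\qquad\cjg\Phi_y,\eta_y\cjd\geq\Lambda .
\]
Let $\Omega_{\Lambda,l}\subset\Omega_0$ be the set of $y$ for which $h_y|_{B(y)}$ and some such $\eta_y$ have $C^p$ norm at most $l$. These sets increase to $\Omega_0$ as $l\to\infty$. By Birkhoff's theorem we can fix a typical point $x$ and $\delta>0$ with the following property: for every $\Lambda$ there is a set $\Omega=\Omega_{\Lambda,l}$ such that
\begin{equation}\label{eq:density}
\sum_{i=1}^n\operatorname{vol}\big(B(x)\cap f^i\Omega\big)\geq\delta n\quad\text{for all large }n.
\end{equation}
In the rest of this step the constants $C$ are independent of $\Lambda$, $l$ and $n$.

For each $i\leq n$, choose a maximal $2$-separated set of typical points $y$ in $\Omega\cap f^{-i}B(x)$. For $\alpha=(i,y)$, the map $T_\alpha=h_x\circ f^i\circ h_y^{-1}$ is triangular. Let $J_\alpha$ be its Jacobian, $t_\alpha$ its constant $c_j$, and $k_\alpha$ its matrix in \eqref{eq:wavelet}. The functions $\eta_\alpha(z,t)=k_\alpha\eta_y(T_\alpha^{-1}z,t-t_\alpha)$ satisfy
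\[
\|\eta_\alpha\|_{L^2}^2=J_\alpha,\qquad\cjg\Phi_x,\eta_\alpha\cjd\geq\Lambda J_\alpha .
\]
For fixed $i$, the sets $f^iB(y)$ are disjoint and lie in a fixed bounded set, while the sets $f^iB_2(y)$ cover almost all of $B(x)\cap f^i\Omega$. Hence \eqref{eq:density} gives $n/C\leq\sum_\alpha J_\alpha\leq Cn$.

The bi-Lipschitz bounds show that $|t_\alpha-\bar c_j(ib,y')|\leq C$ for all $y'\in B(y)$. By Proposition~\ref{prop:charts}(iii), we get $-Cn\leq t_\alpha\leq C$. Suppose that the supports of $\eta_\alpha$ and $\eta_{\alpha'}$ meet, with $i\geq i'$. Then $|t_\alpha-t_{\alpha'}|\leq|I|$, whereas the cocycle identity at a common point gives $t_\alpha-t_{\alpha'}\leq C-\gamma(i-i')$. So $i-i'\leq C$, and the supports have bounded overlap. It follows that $\eta=\sum_\alpha\eta_\alpha$ satisfies
\[
\cjg\Phi_x,\eta\cjd\geq\Lambda n/C,\qquad\|\eta\|_{L^2}^2\leq Cn,\qquad\|\eta\|_{C^p}\leq C_le^{Cn}.
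\]

By the definition of $\Phi_x$ we have $\cjg\Phi_x,\eta\cjd=\cjg D_x,\zeta\cjd$, where
\[
\zeta(z)=-\iint\eta(z_{<j},z_j-e^tw,z_{>j},t)\cdot\nabla q(w)\,dw\,dt .
\]
The function $\zeta$ is supported in a fixed bounded set, and $\|\zeta\|_{C^p}\leq Cn\|\eta\|_{C^p}$. The integral $\int_\R|\widehat{\nabla q}(e^t\omega)|^2dt$ is bounded uniformly in $\omega$. So the Plancherel and Cauchy--Schwarz inequalities give $\|\zeta\|_{L^2}\leq C\|\eta\|_{L^2}$.

Take a large integer $n'$ for which \eqref{eq:logbound} holds, and put $n=\lfloor n'/C_1\rfloor$. If $C_1$ is large enough, independently of $\Lambda$ and $l$, the last term of \eqref{eq:logbound} tends to $0$. We obtain $\Lambda n/C\leq Cn+o(1)$, which is absurd for large $\Lambda$.

\smallskip
\emph{Step 3: conclusion.} By Step 2, $\Theta(x,t)=\Phi_x(h_x(x),t)$ is defined almost everywhere on $X\times\R$. By \eqref{eq:wavelet}, Proposition~\ref{prop:key} applies to it. Thus $\Phi_x(\cdot,t)$ is essentially constant on $\xi(x)$. By equivariance the same holds on each $f^{-n}\xi(f^nx)$, and hence on the whole leaf. Since $e^{-t}\Phi_x(\cdot,t)\to\nabla_{z_j}D_x$ as $t\to-\infty$, this gradient is constant. Its norm satisfies the equation in \eqref{eq:noscale}, so it vanishes. By induction on $j$, $D_x$ is constant.
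\end{proof}

\section{The homogeneous structure}\label{sec:homogeneous}

\subsection{Smoothness of the measure and of the splitting}

\begin{prop}\label{prop:smooth}
The measure $\mu$ is a smooth volume. Every continuous invariant section of a linear extension is smooth. In particular $E_s$ and $E_u$ are smooth, and so are the sections $\beta_0(a)$ and $u$ of Proposition~\ref{prop:cocycle}.
\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:cocycle} to the logarithm of the Jacobian of $\tau(a)$. Continuous invariant functions are constant. So $\tau(a)$ multiplies the measure $e^u\mathrm{vol}$ by the number $e^{\beta_0(a)}$, which must be $1$. After normalization $e^u\mathrm{vol}$ is an SRB measure, hence equal to $\mu$. It is then also the SRB measure of the chamber $-\W$. All the previous results therefore hold for the unstable leaves as well.

By Corollary~\ref{cor:sections} and Lemma~\ref{lem:uniform}, a continuous invariant section is uniformly smooth along stable and unstable leaves. By invariance it is also uniformly smooth along weak stable leaves. Journ\'e's lemma \cite{Jou88} says that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. So the section is smooth.

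This applies to the projectors onto $E_s$ and $E_u$, and to $\beta_0(a)$. It then applies to $(u,1)$, which is an invariant section of the extension $F\oplus\R$ defined by the smooth cocycle $\beta-\beta_0$. In particular the density of $\mu$ is smooth.
\end{proof}

\subsection{Reduction of the derivative}

\begin{lemma}\label{lem:flags}
On a finite cover of $\M$, the Oseledets splitting agrees almost everywhere with a smooth invariant splitting. Each $E^\chi$ has a smooth invariant flag on whose successive quotients $e^{-\chi(a)}d\tau(a)$ is an isometric extension.
\end{lemma}
\begin{proof}
We treat $E_s$, the case of $E_u$ being symmetric. The weak unstable foliation is smooth, and its normal bundle is $E_s$. Its linear holonomy transports $E_s$ smoothly along weak unstable plaques, commutes with the action, and equals $d\tau(a)$ along the orbits. We use twice the following consequence of Fubini's theorem in a foliation chart:
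\begin{quote}
$(*)$ If a measurable invariant section is smooth along almost every stable leaf, and is preserved by this transport along almost every unstable leaf, then it agrees almost everywhere with a smooth section.
\end{quote}
The smooth section is obtained by transporting the values on one typical stable plaque.

Let $F^i=E^{\chi_i}\oplus\dots\oplus E^{\chi_l}$, in the notation of Proposition~\ref{prop:charts}. By Corollary~\ref{cor:sections}, the Oseledets projectors are smooth along almost every stable leaf. The filtration $(F^i)$ is defined by growth rates under $f^{-n}$, so it is preserved by transport along unstable leaves. By $(*)$, the $F^i$ are smooth invariant subbundles.

On almost every stable leaf $W$, the Oseledets projectors identify $F^i/F^{i+1}$ smoothly with $E_i(W)$. The family $\sigma_i$ from the proof of Proposition~\ref{prop:charts} thus becomes an invariant section of the $\mathrm{GL}/L_i$-bundle associated with $F^i/F^{i+1}$, and this section is smooth along almost every stable leaf. The bundle $F^i/F^{i+1}$ has a single Lyapunov exponent, so all fiber exponents of its flag bundle vanish. By the invariance principle (Appendix~\ref{app:invariance}), $\sigma_i$ is preserved by transport along almost every unstable leaf. By $(*)$ it defines a smooth invariant reduction of $F^i/F^{i+1}$ to $L_i$.

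On a connected finite cover we therefore get a smooth invariant flag in each $F^i/F^{i+1}$, with smooth invariant conformal structures on the successive quotients. The lifted volume is ergodic \cite{PS72}. So the cover is a finite extension and is again irreducible, and we replace $\M$ by it. Choose a smooth metric in each conformal class. The logarithm of the conformal factor is a smooth real cocycle. By Propositions~\ref{prop:cocycle} and~\ref{prop:smooth}, a smooth rescaling of the metric makes it constant, and then it equals $\chi_i$.

The growth rates on the $F^i/F^{i+1}$ are now uniform, up to polynomial factors, and distinct. An iterate of the graph transform of $f^{-1}$ therefore contracts the space of continuous complements of $F^{i+1}$ in $F^i$. Its unique fixed point is invariant under the whole action, and it is smooth by Proposition~\ref{prop:smooth}. This complement is $E^{\chi_i}$.
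\end{proof}

\begin{lemma}\label{lem:jordan}
There are an isometric extension $\tau^0$ on $T\M$ and smooth $\tau^0$-invariant endomorphisms $S_a$ of $T\M$ with real eigenvalues such that $d\tau(a)=\tau^0(a)e^{S_a}$. The fields $X_a$ are $\tau^0$-invariant.
\end{lemma}
\begin{proof}
On $E_0$ take $\tau^0=d\tau$ and $S_a=0$. On $E^\chi$, split the flag of Lemma~\ref{lem:flags} smoothly. The generators of $e^{-\chi}d\tau$ then have the form
\[
\X_a=\X_a^0+N_a^{(1)}+N_a^{(2)}+\cdots .
\]
Here $\X^0$ generates the direct sum $\tau^0$ of the isometric extensions on the quotients, and $N^{(s)}_a$ is an endomorphism which lowers the grading by $s$.

Suppose that $N^{(1)},\dots,N^{(s-1)}$ are $\tau^0$-invariant. The terms of degree $s$ in $[\X_a,\X_{a'}]=0$ read
\[
\X^0_aN^{(s)}_{a'}-\X^0_{a'}N^{(s)}_a=-\sum_{0<i<s}[N^{(i)}_a,N^{(s-i)}_{a'}].
\]
The right side is $\tau^0$-invariant, and the left side is orthogonal in $L^2(\mu)$ to all invariant sections. Hence both vanish. So $N^{(s)}$ is the derivative at $a=0$ of a smooth cocycle in the isometric extension formed by the endomorphisms of degree $s$. By Propositions~\ref{prop:cocycle} and~\ref{prop:smooth}, there is a smooth $u$ of degree $s$ such that $N_a^{(s)}-\X^0_au$ is invariant for all $a$. Changing the splitting by $1+u$ replaces $N_a^{(s)}$ by this invariant section, and does not affect the lower degrees.

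After finitely many steps the nilpotent endomorphism $N_a=\sum_sN_a^{(s)}$ is $\tau^0$-invariant. We put $S_a=\chi(a)-N_a$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:conformal}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give $\M$ the metric preserved by $\tau^0$. Define a connection $\nabla$ on $T\M$ as follows. Along the orbits put $\nabla_{X_a}=\X_a^0$. Along $E_s$ and $E_u$, let its parallel transport be the stable and unstable holonomy of $\tau^0$. This connection is continuous, metric and $\tau^0$-invariant. It is a section of the linear extension $\operatorname{Hom}(J^1T\M,T^*\M\otimes T\M)$, so it is smooth by Proposition~\ref{prop:smooth}.

By construction every smooth $\tau^0$-invariant tensor is parallel. In particular the $X_a$ and the $S_a$ are parallel. Lemma~\ref{lem:jordan} then shows that each $\tau(a)$ is an affine map for $\nabla$. So the torsion $\mathsf T$ and the curvature $\mathsf R$ are invariant under $d\tau$.

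Let $\mathsf Q$ be a smooth tensor invariant under $d\tau$. Since $\tau^0$ is isometric and $\M$ is compact, $t\mapsto e^{tS_a}\mathsf Q(x)$ is bounded on $\R$. The eigenvalues of $S_a$ on tensors are real, so $S_a\mathsf Q=0$. Thus $\mathsf Q$ is $\tau^0$-invariant, hence parallel. We conclude that $\nabla\mathsf T=0$ and $\nabla\mathsf R=0$.

A metric connection on a closed manifold is complete. On the universal cover $\widetilde\M$, every linear isomorphism between tangent spaces which preserves $\mathsf T$ and $\mathsf R$ is therefore the differential of an affine diffeomorphism \cite[Ch.~VI, \S7]{KN63}. Let $G$ be the Lie group of affine isometries of $\widetilde\M$ which preserve all the $X_a$. Fix a frame $e$. Applying the last statement to parallel transports, we see that $G$ is transitive and that the orbit $Ge\simeq G$ in the frame bundle is invariant under parallel transport. Thus $\M=\Gamma\backslash G/K$, where $K$ is the compact stabilizer of a point and $\Gamma=\pi_1(\M)$ is a cocompact lattice.

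The horizontal lifts of the $X_a$ are tangent to $Ge$. They are invariant under $G$ on the left and under $K$ on the right. They commute, because $\mathsf R(X_a,X_{a'})=[\X^0_a,\X^0_{a'}]=0$. Hence they generate the right translations by a homomorphism $\iota$ from $\a$ to the centralizer of $K$, and $\tau$ is homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conformal}]
Irreducibility was used only in the proof of Proposition~\ref{prop:key}, to show that $\nu$ has zero entropy. Under the present assumptions each $c_j$ is cohomologous to a Lyapunov functional $\chi$, so we can take $c'=\chi$ in that proof. Then $\pi'$ is invariant under $\ker\chi$. On a finite extension, $\ker\chi$ has finitely many ergodic components. They are permuted transitively by the connected group $\a$, so there is only one. Thus $\pi'$ is constant and $\nu$ is a point mass.
\end{proof}

\section{Exponential mixing and rank one factors}\label{sec:mixing}

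A rank one factor of positive entropy makes two distant orbit segments share an amount of information proportional to their length. We show that exponential mixing forbids this. We write $H$ for Shannon entropy and $I$ for mutual information.

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Suppose that \eqref{eq:factor} holds on a finite extension $X$, with a flow of positive entropy. The cocycle $c=\chi\circ\mathbf c$ satisfies $|c(a,x)|\leq C|a|$, and its mean $\bar\chi$ is nonzero. Choose an exponentially mixing $a\in\ker\bar\chi$, and choose $a_1$ with $\bar\chi(a_1)=2$.

We may assume that $g_t$ is a continuous flow on a compact metric space. Choose a finite partition $\mc P$ of $Y$ with null boundary and $h(g_1,\mc P)>0$. Let $\mc N(x)$ be the list of the atoms of $\mc P$ containing $g_i\pi(x)$, for $0\leq i<n$. The density of $\pi_*\mu$ with respect to $\nu$ is bounded above and below. By concavity of entropy,
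\begin{equation}\label{eq:lower}
H(\mc N(x))\geq n/C\qquad\text{when $x$ has law $\mu$}.
\end{equation}

Let $e^{\Lambda|t|}$, with $\Lambda>0$, bound the Lipschitz constant of $\tau(ta_1)$. Take a smooth partition of unity $(\phi_i)$ on $\M$ whose supports have diameter at most $e^{-2\Lambda n}$, with $e^{O(n)}$ elements of $C^p$ norm $e^{O(n)}$. Let $\mc Q(x)$ be a random index, equal to $i$ with probability $\phi_i(x)$. Put $x'=(C_0na+a')x$, where $a'$ has law $\rho$ and all auxiliary choices are independent. If $C_0$ is large, \eqref{eq:mixing} shows that the joint law of $\mc Q(x)$ and $\mc Q(x')$ is exponentially close in total variation to the product of the marginals. So $I(\mc Q(x);\mc Q(x'))\to0$. We claim that
\begin{equation}\label{eq:claim}
H(\mc N(x')\mid\mc Q(x))=o(n),\qquad H(\mc N(x')\mid\mc Q(x'))=o(n).
\end{equation}
Since $H(\mc N')\leq H(\mc N'|\mc Q)+H(\mc N'|\mc Q')+I(\mc Q;\mc Q')$ for any three discrete random variables, and $x'$ has law $\mu$, this contradicts \eqref{eq:lower}.

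By \eqref{eq:mean} we have $\pi(x')=g_s\pi(x)$ with $s/n\to0$ in $L^1$. We prove the first estimate in \eqref{eq:claim} using only this fact, so the second is the special case $x'=x$. Fix $\eps\in(0,1)$ and $L>1$, and put $x_i=(iLa_1)x$ for $0\leq i\leq n/L$. Then
\[
\pi(x_i)=g_{t_i}\pi(x'),\qquad t_i=c(iLa_1,x)-s .
\]
Consecutive $t_i$ differ by at most $CL$. The first is $o(n)$ and the last is $2n+o(n)$, in $L^1$. So on average all but $o(n)$ integers of $[0,n)$ lie in some interval $[t_i,t_i+CL]$. The list of the $t_i$, rounded to $\eps\Z$, has entropy at most $\frac nL\log(C'L/\eps)+o(n)$.

Let $\mc R$ be the finite partition of $X$ which records the atoms of $\mc P$ containing $g_t\pi(x)$ for $t\in\eps\Z\cap[0,CL+2]$. For each integer $k$ as above, the rounded times and the list $(\mc R(x_i))_i$ tell us the atom containing $g_{k'}\pi(x')$ for some $k'$ with $|k'-k|\leq2\eps$. This is the $k$-th entry of $\mc N(x')$, except for an expected proportion of indices which tends to $0$ with $\eps$, because $\mc P$ has null boundary. By Fano's inequality,
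\[
H\big(\mc N(x')\mid(\mc R(x_i))_i\big)\leq\delta(\eps)n+\frac nL\log(C'L/\eps)+o(n),
\]
where $\delta(\eps)\to0$ as $\eps\to0$, independently of $L$.

Finally, $H((\mc R(x_i))_i\mid\mc Q(x))=o(n)$. Indeed, $\tau(La_1)$ has the same finite entropy on $X$ as on $\M$. So, for suitable finite partitions $\mc R'$ of $\M$ with null boundary, the $\mc R$-name has arbitrarily small conditional entropy rate given the $\mc R'$-name. Moreover $\mc Q(x)$ locates the projection of each $x_i$ within distance $e^{-\Lambda n}$, so it determines on average all but $o(n)$ entries of the $\mc R'$-name. Letting $n\to\infty$, then $L\to\infty$, then $\eps\to0$ gives \eqref{eq:claim}.
\end{proof}

\appendix
\section{Tools from smooth ergodic theory}\label{app}

\subsection{Normal forms}\label{app:normal}
We use \cite[Theorem 2.5 and Corollary 2.4]{KS17}. Let $f$ be a smooth diffeomorphism of a closed manifold, preserving an ergodic measure with negative exponents $-w_1<\dots<-w_l<0$. For $x$ in a conull union of stable manifolds there are smooth charts $W^s(x)\to T_xW^s(x)$, measurable in $x$ and tangent to the identity. The transition maps between charts on one leaf are \emph{sub-resonance polynomials}: the component in the $i$-th Oseledets space has weighted degree at most $w_i$, the $j$-th space having weight $w_j$. Every smooth measure preserving diffeomorphism which commutes with $f$ acts in these charts by sub-resonance polynomials, on almost every leaf.

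\subsection{Measures on flag manifolds}\label{app:flags}
The orbits of $\mathrm{GL}_n(\R)$ on the probability measures on the manifold of full flags are locally closed, and the stabilizers are amenable \cite[\S3.2]{Zim84}. A closed amenable subgroup of $\mathrm{GL}_n(\R)$ has a finite index subgroup which preserves a flag and a conformal structure on each successive quotient \cite{Moo79}.

\subsection{Increasing partitions}\label{app:partition}
In the setting of Section~\ref{sec:prelim} there is a measurable partition $\xi$ such that, for almost every $x$, the atom $\xi(x)$ is a neighborhood of $x$ in $B(x)$, $f\xi(x)\subset\xi(fx)$, and $\bigcup_nf^{-n}\xi(f^nx)=W^s(x)$; see \cite{LS82}. Rokhlin's theorem \cite[\S12]{Rok67} concerns an automorphism $T$ of a standard probability space and a measurable partition $\zeta$. If $T\zeta$ refines $\zeta$ and $\bigvee_nT^n\zeta$ is the partition into points, then every zero entropy factor of $T$ is $\zeta$-measurable.

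\subsection{The invariance principle}\label{app:invariance}
We use the version in \cite[\S4]{ASV13} of a principle due to Ledrappier and Avila--Viana. Let $f$ be a volume preserving partially hyperbolic diffeomorphism. Consider a smooth extension of $f$ with compact fibers which has invariant unstable holonomies, and an invariant measure projecting to the volume whose fiber exponents vanish. Then, over a set of full volume, the conditional measures on the fibers are invariant under the unstable holonomies.

\end{document}
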